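# The motion of phase boundaries in the North-East-Center model at all temperatures

Claude

*Autonomous unpublished manuscript*

## Abstract

We study Toom's North-East-Center automaton with heat-bath noise at inverse temperature $\beta$. We find the law of motion of its phase boundaries in closed form, from weak noise up to the critical point $\cosh 2\beta=2$. A straight boundary moves at a speed given by the middle root of an explicit cubic. A general macroscopic pattern follows the viscosity solution of the associated non-convex Hamilton–Jacobi equation. Away from the boundaries, the process agrees cell by cell with one of the two stationary phases, except with exponentially small probability.

Three consequences hold in the whole ordered regime. Convex islands have explicit shapes and lifetimes. Each phase is reached exponentially fast and has exponentially decaying correlations in space and time. A sufficiently coarse random pattern converges to the phase of its majority, however slim that majority is.

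## Introduction

Equilibrium statistical mechanics describes the phases of a spin system by Gibbs measures, and the boundary between two phases by a surface tension. For the planar Ising model both are known at every temperature. How such a boundary moves is a harder question [Sp]. For Glauber dynamics the law of motion has been established at zero temperature [LST]. Recent progress at positive temperature concerns mixing and ordering times [GG, GS].

For probabilistic cellular automata (PCA) this question comes first, because the motion of boundaries is what keeps the phases alive. Toom's stability theorem [To] starts from the speeds of straight fronts in the noiseless automaton: if they force islands to shrink, the phase survives a weak noise. Ponselet's thesis [Po] builds on the same speeds to prove exponential convergence (see also [dMP]) and to bound the probability of large minority blocks. Other contour and coarse-graining arguments rest on the same geometry [BrG, SST, CL].

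These arguments need the noise to be weak, and the thesis lists the approach to the transition among its open questions. At finite noise, the accepted picture [BG] is that fronts still move at definite speeds, which the noise has modified. We know of no derivation of these speeds. The exact results on Toom interfaces concern an effective one-dimensional model of the weak-noise limit [DLSS, CKR]. At finite noise, shrinking speeds have been measured in simulations [BG, GP].

Here we solve the problem for the North-East-Center model when its noise is of heat-bath type. We compute the speed of a front in every direction and at every temperature below the critical one. We then prove that these speeds govern arbitrary macroscopic patterns. To our knowledge, no explicit law of motion had been proved for a short-range planar spin dynamics throughout its ordered phase.

Our starting point is known. The heat-bath step is a star-triangle transformation, so it preserves the Ising measure of the triangular lattice. This observation goes back to Domany [Do]; see also [LMS]. It says nothing by itself about motion or relaxation, and we extract both from two further exact statements.

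- In a strip, the dynamics rearranges the layers of an Ising graph, in the spirit of Baxter's Z-invariance [Ba]. The position of an interface can then be computed at all times, using Kadanoff–Ceva fermions [KC] as in [AR].
- In a triangular prism bounded by mirror planes, the dynamics with frozen boundary spins still preserves an Ising measure. This lets us control the relaxation from a homogeneous configuration.

The passage from straight fronts to general patterns uses monotone schemes [BS], as is done for growth models in [Re, Zh].

## 1. Formalism

### 1.1 The model

Each cell $x\in\mathbb Z^2$ carries a spin $\pm1$, and all cells are updated independently at each time step. If the cells $x$, $x+(1,0)$ and $x+(0,1)$ carry the spins $a,b,c$, the new spin at $x$ equals $s$ with probability

$$p(s\mid a,b,c)=\frac{e^{\beta s(a+b+c)}}{2\cosh\beta(a+b+c)} .\tag{1}$$

The majority rule is disobeyed with probability at most $1/(1+e^{2\beta})$, so this PCA belongs to the class studied in [Po]. Throughout, $q=\cosh2\beta$.

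We label the space-time point $(x,t)$ by $z=(x_1,x_2,-t-x_1-x_2)\in\mathbb Z^3$. Its time is $t(z)=-(z_1+z_2+z_3)$, and its three *parents* are $z+e_1$, $z+e_2$, $z+e_3$. We draw $z$ in the plane at

$$\bar z=z_1u_1+z_2u_2+z_3u_3,\qquad u_j=\big(\cos\tfrac{2\pi j}3,\ \sin\tfrac{2\pi j}3\big).$$

This amounts to a linear change of coordinates in the frame that moves with velocity $-(\frac13,\frac13)$. Each time layer is a triangular lattice, in which two points are neighbors when they share a parent. Information travels at speed at most $1$. The model is invariant under translations of $\mathbb Z^3$, permutations of the coordinates, and reversal of all spins.

We construct all *trajectories* from the same independent uniform variables $U(z)$, called the noise. The spin at $z$ is $+1$ if and only if $U(z)\le p(+1\mid\text{parents})$. This coupling preserves order. For two ordered spins, the probability that they differ is half the difference of their means.

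Let $\xi^{+,s}$ be the trajectory started at time $s$ from the all-plus configuration. It decreases to a stationary trajectory $\xi^+$ as $s\to-\infty$. Define $\xi^{-,s}$ and $\xi^-$ symmetrically. We call $\xi^\pm$ the two *phases*. Finally, let

$$\Delta(t)=\mathbb P\big(\xi^{+,0}(z)\ne\xi^+(z)\big),\qquad t(z)=t.$$

This is a non-increasing function of $t$.

### 1.2 The Ising model

The star-triangle identity reads

$$\cosh\beta(a+b+c)=\text{const}\cdot e^{K(ab+bc+ca)},\qquad e^{4K}=2q-1 .\tag{2}$$

It gives $\beta\ge 2K$, $\cosh2K=q/\sqrt{2q-1}$ and $\sinh 2K=(q-1)/\sqrt{2q-1}$.

Let $\mu^\pm$ be the extremal Ising measures on the triangular lattice with coupling $K$, and let $\pm m$ be their magnetizations. Besides the FKG and Griffiths inequalities, we use two classical facts.

**(I1)** We have $m>0$ if and only if $q>2$. In that case the Kramers–Wannier dual model on the honeycomb lattice has an exponentially decaying two-point function [ABF, CD].

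**(I2)** Let $q>2$, and let $\Lambda$ contain the disc of radius $r$ around a site. With plus boundary condition on $\Lambda$, the magnetization at that site lies between $m$ and $m+Ce^{-cr}$. This follows from (I1) and the random-cluster representation, as in [CCS].

The letters $C$ and $c$ denote positive constants, which may change from line to line.

## 2. Results

Let $q>2$ and consider the cubic equation

$$2(2q-1)(q+1)\,w^3-3(q^2+2q-2)\,w+(q-2)^2\cos3\vartheta=0 .\tag{3}$$

When $\cos3\vartheta=1$ its roots are $-1$, $w_*$ and $1-w_*$, where

$$w_*=\frac12\left(1-\frac{3\tanh\beta}{\sqrt{2\cosh2\beta-1}}\right)\in\big(0,\tfrac12\big).\tag{4}$$

Hence (3) has three simple real roots for every $\vartheta$. For $\mathbf n=(\cos\vartheta,\sin\vartheta)$, let $w(\mathbf n)$ be the middle root. It is a smooth function of $\mathbf n$, and

$$|w|\le w_*,\qquad w(u_j)=w_*,\qquad w(-\mathbf n)=-w(\mathbf n).$$

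Put $H(k)=|k|\,w(k/|k|)$ and $H(0)=0$. For a Lipschitz function $f_0$ on $\mathbb R^2$, the problem

$$\partial_tf+H(\nabla f)=0,\qquad f(\cdot,0)=f_0,\tag{5}$$

has a unique Lipschitz viscosity solution, and the comparison principle holds [CrL]. The level lines of $f$ with normal $\mathbf n$ move at speed $w(\mathbf n)$.

**Theorem 1 (law of motion).** *Let $q>2$, let $f$ solve (5), and let $\mathcal K$ be a compact subset of $\{t>0,\ f>0\}$. There are $C,c>0$ such that, for all $L\ge1$, the following holds with probability at least $1-Ce^{-cL}$. Every trajectory $\xi$ that satisfies*

$$\xi(z)\ge\xi^+(z)\quad\text{whenever }t(z)=0\text{ and }f_0(\bar z/L)>0$$

*also satisfies*

$$\xi(z)=\xi^+(z)\quad\text{whenever }\big(\bar z/L,\ t(z)/L\big)\in\mathcal K .$$

*The same holds for $\xi^-$, with the inequalities on $f$, $f_0$ and $\xi$ reversed.*

In particular, the theorem applies when the initial spins are the signs of $f_0(\bar z/L)$.

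**Corollary 1 (convex islands).** *Let $A$ be a convex body with support function $h_A$. Start with minus spins on $LA$ and plus spins elsewhere. In the sense of Theorem 1, the minus phase at time $Lt$ occupies $LA_t$, where*

$$A_t=\{x:\ \mathbf n\cdot x<h_A(\mathbf n)+t\,w(\mathbf n)\ \text{ for all }\mathbf n\}.$$

*The plus phase occupies the points where the opposite strict inequality holds for some $\mathbf n$. In particular, a disc of radius $L$ lives for a time $(1+o(1))L/w_*$.*

For the next result, tile the plane by regular hexagons of side $L$. Give each hexagon the sign $+$ with probability $\rho$ and the sign $-$ otherwise, independently. Start each cell with the sign of its hexagon.

**Theorem 2 (the majority wins).** *Let $q>2$ and $\rho>\frac12$. For all $L\ge L_0(\beta,\rho)$ there are $C,c>0$ such that*

$$\mathbb P\big(\xi(z)\ne\xi^+(z)\big)\le Ce^{-c\,t(z)}\quad\text{for all }z\text{ with }t(z)\ge0 .$$

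*For $\rho<\frac12$ the same holds with $\xi^-$. In particular $\Delta(t)\le Ce^{-ct}$, and the correlations of $\xi^\pm$ decay exponentially in space and in time.*

*Remark 1.* The range $q>2$ is optimal, since the PCA is ergodic for $q\le2$ (Proposition 1). For this noise, Theorem 2 extends the exponential convergence of [Po, Chapter 8] up to the critical point. For the noiseless rule, the threshold $\rho=\frac12$ was found in [BFMM], with single cells in place of hexagons.

*Remark 2.* As $\beta\to\infty$, $H(k)$ tends to minus the median of the three numbers $k\cdot u_j$. These are the noiseless speeds used in [To, Po]. As $q\downarrow2$ we have $w\sim\frac1{18}(q-2)^2\cos3\vartheta$, so erosion stops at the critical point with exponent $2$. For a related continuous-time model, simulations gave the exponent $2.5\pm0.2$ [GP].

## 3. The two phases

Fix a large integer $\ell$. The *gaps* of a point $z$ are

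$$d_1=z_1-z_2,\qquad d_2=z_2-z_3,\qquad d_3=z_3-z_1+\ell .$$

The set $\mathcal P=\{d_1,d_2,d_3\ge1\}$ is a prism along the time axis, with an equilateral cross-section. Let $\mathcal P_t$ be its section at time $t$. We freeze all spins outside $\mathcal P$ to $+1$.

**Lemma 1.** *There are laws $\pi_t$ on the configurations of $\mathcal P_t$ such that the frozen dynamics maps $\pi_t$ to $\pi_{t+1}$. Each $\pi_t$ is an Ising measure with coupling $K$ and with boundary fields. These fields vanish where all gaps exceed $2$, and they are at least the fields created by the plus boundary condition.*

*Proof.* Consider the Ising measure on $\mathcal P_t\cup\mathcal P_{t+1}$ with coupling $\beta$ between each point and its parents, and plus spins outside. Given layer $t$, its layer $t+1$ is distributed according to the frozen dynamics. It therefore suffices to show that a layer has the same marginal whether it is paired with its parents or with its children. This marginal will be $\pi_t$.

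Sum out the other layer. By (2), each free point of that layer creates couplings $K$ among the three points it touches. Each frozen point creates a field $\beta$ on them.

Up to a cyclic permutation, the gaps change as follows from a point $z$ to a neighbor $z'$, to their common parent and to their common child.

| neighbor | common parent | common child |
|---|---|---|
| $(-2,1,1)$ | $(-1,1,0)$ | $(-1,0,1)$ |
| $(2,-1,-1)$ | $(1,0,-1)$ | $(1,-1,0)$ |

If $z$ and $z'$ are in $\mathcal P$, so are their common parent and child. Both marginals thus have the coupling $K$.

We now compare the fields at $z\in\mathcal P$. The number of frozen parents of $z$ equals the number of gaps equal to $1$, and so does the number of frozen children. In addition, a frozen neighbor contributes a field $K$ when the common parent (respectively child) is free.

- For a neighbor of the first type, this happens exactly when $d_1=2$, in both marginals.
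- For a neighbor of the second type, it happens when $d_2=1<d_3$ in one marginal and when $d_3=1<d_2$ in the other.

The last two counts agree after summing over cyclic permutations. So the marginals coincide.

Finally, a frozen parent accounts for at most two frozen neighbors, and $\beta\ge2K$. This gives the lower bound on the fields. ∎

For $x\in\mathbb R^2$ and $r\ge1$, let $\eta^{x,r}$ be the process started from plus at time $0$ and frozen to plus outside the cylinder $|\bar z-x|\le r$. Let $\tilde\eta^{x,r}$ be the same process started at time $-\infty$. Then $\xi^+\le\tilde\eta^{x,r}\le\eta^{x,r}$ and $\xi^{+,0}\le\eta^{x,r}$.

**Proposition 1.** *For every $\beta$, the phases $\xi^\pm$ have law $\mu^\pm$ at each time. In particular, the PCA is ergodic if and only if $q\le2$. If $q>2$, then*

$$\mathbb P\big(\tilde\eta^{x,r}(z)\ne\xi^+(z)\big)\le Ce^{-cr}\quad\text{for }|\bar z-x|\le r/2.\tag{6}$$

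*Proof.* By Lemma 1 and FKG, $\pi_t$ lies between the plus measure of $\mathcal P_t$ and the plus measure of the sites whose gaps all exceed $2$. Hence $\pi_t\to\mu^+$ as the prism grows in all directions. So $\mu^+$ is invariant, and the law of the maximal trajectory $\xi^+$ dominates it.

The frozen dynamics is a finite chain with positive transition probabilities. Started at time $-\infty$, it therefore has law $\pi_t$. It dominates $\xi^+$, which gives the reverse domination.

For (6), inscribe in the cylinder a prism that contains the disc of radius $cr$ around $\bar z$. The process frozen outside this prism dominates $\tilde\eta^{x,r}$, and (I2) applies. ∎

From now on, $q>2$.

## 4. Fronts at equilibrium

This section constructs special initial laws whose interface can be followed exactly.

**Proposition 2.** *Let $\mathbf n$ be a unit vector and $\delta>0$. There are $C,c>0$ such that, for every integer $T\ge1$, every $x\in\mathbb R^2$ and every $h\in\mathbb R$, some initial law $\nu$ has the following properties.*

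*(a) In a strip containing the disc of radius $5T$ around $x$, the law $\nu$ is a mixture of Ising measures with various boundary conditions.*

*(b) Let $\zeta$ be the trajectory started from $\nu$, and let $0\le t(z)\le T$ and $|\bar z-x|\le2T$. For either choice of sign,*

$$\pm\big(\mathbf n\cdot(\bar z-x)-h-w(\mathbf n)\,t(z)\big)\ge\delta T\quad\Longrightarrow\quad\pm\,\mathbb E\,\zeta(z)\ge m-Ce^{-cT}.$$

### 4.1 Layered graphs

We return to the coordinates $(x_1,x_2)$. We call $\{x_1=j\}$ the column $j$, and we call $x_2$ the height. For configurations $\sigma,\tau$ of two successive columns, we use the Boltzmann factors

$$D=e^{K\sum_y\sigma_y\sigma_{y+1}},\qquad R=e^{\beta\sum_y\sigma_y\tau_y},\qquad Z_J=e^{J\sum_y\sigma_y(\tau_y+\tau_{y-1})}\quad(J=K\text{ or }\beta).$$

A word $\omega$ in these letters defines an Ising model on a planar graph with finitely many columns. The letter $D$ adds edges inside the current column, and the other letters join that column to a new one. Put

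$$\mathsf A=DZ_K,\qquad \mathsf B=DR,\qquad \mathsf V=Z_\beta Z_K,\qquad\omega_t=\mathsf V^t\mathsf A^{2N-2t}\mathsf B^tD\quad(0\le t<N).$$

The *core* of $\omega_t$ is the strip of triangular lattice spanned by the middle factor. We number its columns from $-N+t$ to $N-t$. Thus $\omega_0$ is the triangular lattice on the columns $-N,\dots,N$.

On the first and last columns we impose either plus spins or steps. The *step at $y$* is the configuration equal to $-1$ at heights $\le y$ and to $+1$ above. The graph has finite width, so each boundary condition has a unique Gibbs measure. It is the limit of the measures with a height cutoff. With steps, we freeze the spins to $+1$ above the cutoff and to $-1$ below it.

**Lemma 2.** *Start the PCA from the Gibbs measure of $\omega_0$. At time $t$, its law on the columns $|x_1|\le N-t$ is the core marginal of the Gibbs measure of $\omega_t$ with the same boundary condition.*

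*Proof.* The core together with its edges is a word $(DZ_K)^nD$. By (1) and (2), adding the updated spins replaces each factor $DZ_K$ by $Z_\beta R$. Summing over the old interior columns then replaces each factor $RZ_\beta$ by $Z_KD$. Hence

$$(DZ_K)^nD\ \longrightarrow\ Z_\beta(RZ_\beta)^{n-1}RD\ \longrightarrow\ Z_\beta Z_K\,(DZ_K)^{n-2}D\,RD .$$

These operations are local, so they map Gibbs measures to Gibbs measures. They do not touch the two end columns of the core. Since $D(RD)^t=\mathsf B^tD$, the lemma follows by induction. ∎

### 4.2 Transfer matrices

Consider the partition function of $\omega$ with steps at $0$ on the left and at $y$ on the right, divided by the all-plus partition function $Z_+$. Let $G_\omega(y)$ be its limit as the cutoff is removed.

By duality, $G_\omega(y)$ is the two-point function of the dual model between the faces next to the two steps, times $e^{-2K}$ for each letter $D$ at an end of $\omega$. It decays exponentially in $y$, because the dual graph has finite width. Put $\hat G_\omega(s)=\sum_ye^{sy}G_\omega(y)$.

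To the letters we attach the matrices

$$M_D=\begin{pmatrix}\cosh2K&\sinh2K\\ \sinh2K&\cosh2K\end{pmatrix},\qquad M_R=\frac1{\sinh2\beta}\begin{pmatrix}q&-e^{s}\\-e^{-s}&q\end{pmatrix},$$

$$M_{Z_J}=\frac1{\sinh2J}\begin{pmatrix}\alpha_J&\alpha_J-e^s\\ \alpha_J-1&\alpha_J\end{pmatrix},\qquad\alpha_J=\frac{\cosh^22J}{1+e^{-s}} .$$

Let $M_\omega$ be their product along $\omega$, and let $\mathbf 1=(1,1)^\top$.

**Lemma 3.** *For imaginary $s$ near $0$, we have $\hat G_\omega(s)=2/(\mathbf 1^\top M_\omega\mathbf 1)$.*

*Proof.* We work with a height cutoff, and we cut the word at some column, whose spins we call $\sigma$. Let $\Psi(\sigma)$ be the partition function of the left part, with the step at $0$ on its first column. Let $\Phi(\sigma)$ be that of the right part, with plus boundary spins. Let $\Gamma_y$ reverse all spins at heights $\le y$. Define

$$\langle X\rangle_y=Z_+^{-1}\sum_\sigma\Psi(\Gamma_y\sigma)\,X\,\Phi(\sigma),\qquad a(y)=\langle\sigma_y\rangle_y,\qquad b(y)=\langle\sigma_{y+1}\rangle_y .$$

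The observable $X$ may involve the spins $\tau$ of the next column, which are summed inside $\Phi$. Let $a',b'$ be the same functions with the cut moved one letter to the right. We relate them to $a,b$ using $e^{2J\sigma\tau}=\cosh2J+\sigma\tau\sinh2J$.

*The letter $D$.* Since $D(\sigma)=D(\Gamma_y\sigma)e^{2K\sigma_y\sigma_{y+1}}$, we get $(a,b)^\top=M_D(a',b')^\top$.

*The letter $R$.* Here $a'(y)=\langle\tau_y\rangle_y$ and $b'(y)=\langle\tau_{y+1}\rangle_y$. The change of variable $\sigma_y\to-\sigma_y$ turns $\langle\cdot\rangle_y$ into $\langle\,\cdot\,e^{-2\beta\sigma_y\tau_y}\rangle_{y-1}$. Therefore

$$a(y)=\sinh2\beta\;b'(y-1)-q\,b(y-1),\qquad a'(y)=q\,b'(y-1)-\sinh2\beta\;b(y-1).$$

*The letter $Z_J$.* Here

$$a'(y)=\langle\tau_ye^{-2J\sigma_{y+1}\tau_y}\rangle_y,\qquad b'(y-1)=\langle\tau_ye^{-2J\sigma_y\tau_y}\rangle_y .$$

Reversing $\sigma_{y+1}$ also gives

$$\langle\sigma_{y+1}e^{-2J\sigma_{y+1}\tau_{y+1}}\rangle_{y+1}=-\langle\sigma_{y+1}e^{-2J\sigma_{y+1}\tau_y}\rangle_y .$$

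With $d(y)=\langle\tau_y\rangle_y$, these three identities read

$$\begin{aligned}a'(y)&=\cosh2J\;d(y)-\sinh2J\;b(y),\\ b'(y-1)&=\cosh2J\;d(y)-\sinh2J\;a(y),\\ \cosh2J\,\big(b(y)+a(y+1)\big)&=\sinh2J\,\big(d(y)+d(y+1)\big).\end{aligned}$$

Each of these functions is bounded by a constant times a dual two-point function. So it decays exponentially in $y$, uniformly in the cutoff. We remove the cutoff along a subsequence and take generating functions. In each case, solving the relations gives $(\hat a,\hat b)^\top=M(\hat a',\hat b')^\top$, where $M$ is the matrix of the letter.

At the right end of the word, $a=b=G_\omega$. At the left end, $\Gamma_y\sigma$ must be the step at $0$. This forces $\sigma_y=-\sigma_{y+1}$ for $y\neq0$, and $\sigma\equiv+1$ for $y=0$. Hence $a+b=2\delta_0$ there, and the formula follows. ∎

With $Q=q^2/\big((q-1)(1+e^{-s})\big)$, direct multiplication gives

$$M_{\mathsf A}=M_DM_{Z_K}=M_{Z_\beta}M_R=\begin{pmatrix}Q-1&Q-\frac{qe^s}{q-1}\\[2pt] Q-\frac q{q-1}&Q-e^s\end{pmatrix}.$$

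Likewise $M_{Z_K}M_D=M_RM_{Z_\beta}$, and this is the same matrix with its diagonal entries exchanged. It follows that

$$M_{\mathsf A}M_{\mathsf B}=M_{\mathsf B}M_{\mathsf A},\qquad M_{\mathsf V}M_{\mathsf B}=M_{\mathsf A}^2 .\tag{7}$$

In particular, $G_{\omega_t}=G_{\omega_0}$.

We now take $s$ real, with $|s|\le\gamma:=\log(q-1)$. Put

$$v=(q-1)(1+\cosh s),\qquad\Theta=(q^2-v)^2-2(q-1)v .$$

Then $v\le q^2/2$, and so $\Theta\ge q^2(q-2)^2/4>0$. The eigenvalues of $M_{\mathsf A}$ are $e^{s/2\pm\gamma_{\mathsf A}}$ and those of $M_{\mathsf B}$ are $e^{\pm\gamma_{\mathsf B}}$. From the traces we obtain

$$\cosh\gamma_{\mathsf A}=\frac{q^2-v}{\sqrt{2(q-1)v}},\qquad\sinh\gamma_{\mathsf A}=\sqrt{\frac{\Theta}{2(q-1)v}},\tag{8}$$

$$\cosh\gamma_{\mathsf B}=\frac{q^2+q-1-v}{\sqrt{(q^2-1)(2q-1)}},\qquad\sinh\gamma_{\mathsf B}=\sqrt{\frac\Theta{(q^2-1)(2q-1)}} .\tag{9}$$

Set $\lambda_{\mathsf A}=-s/2-\gamma_{\mathsf A}$ and $\lambda_{\mathsf B}=-\gamma_{\mathsf B}$. Note that $\lambda_{\mathsf A}(0)=-\gamma$.

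**Lemma 4.** *Suppose that $M_\omega$ equals $M_{\mathsf A}^iM_{\mathsf B}^j$ or $M_{\mathsf A}^iM_{\mathsf B}^jM_D$, where $i,j\in\mathbb Z$ and $i\gamma_{\mathsf A}+j\gamma_{\mathsf B}\ge0$ on $[-\gamma,\gamma]$. Then, on that interval and with constants depending only on $\beta$,*

$$c\le\hat G_\omega(s)\,e^{-i\lambda_{\mathsf A}(s)-j\lambda_{\mathsf B}(s)}\le C .$$

*Proof.* Since $M_D\mathbf 1=e^{2K}\mathbf 1$, a final $M_D$ only contributes a constant. The matrices $M_{\mathsf A}$ and $M_{\mathsf B}$ commute and have simple eigenvalues. At $s=0$, the vector $\mathbf 1$ is the dominant eigenvector of both. By continuity they have the same dominant projector $\Pi$ on the whole interval.

Let $\kappa=\mathbf 1^\top\Pi\mathbf 1$. Then

$$2\cosh\gamma_{\mathsf B}+2(\kappa-1)\sinh\gamma_{\mathsf B}=\mathbf 1^\top M_{\mathsf B}\mathbf 1=\frac{2e^{2K}(q-\cosh s)}{\sinh2\beta}.$$

By (9), $\kappa-1$ has the sign of $q-1-\cosh s$. Hence $\kappa\ge1$. Now

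$$\mathbf 1^\top M_{\mathsf A}^iM_{\mathsf B}^j\mathbf 1=e^{-i\lambda_{\mathsf A}-j\lambda_{\mathsf B}}\Big(\kappa+(2-\kappa)e^{-2(i\gamma_{\mathsf A}+j\gamma_{\mathsf B})}\Big),$$

and the bracket lies between $1$ and $\max(\kappa,2)$.

So the rational function of $e^s$ in Lemma 3 has no pole for $s\in[-\gamma,\gamma]$. The series $\hat G_\omega$ has nonnegative coefficients. By Pringsheim's theorem it converges to that function on the whole interval. ∎

### 4.3 Where the interface lies

We recall the random-line representation, which holds on any finite ferromagnetic graph (see [PV]). The two-point function between vertices $F$ and $F'$ is a weighted sum over the edge sets that have odd degree exactly at $F$ and $F'$. Fix an order of the edges. Explore such a set from $F$, always following its first unexamined edge at the current vertex, until $F'$ is reached. The resulting path is the *line*. Given the line, the remainder is an even subgraph of the unexamined edges, with its natural weight.

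Griffiths' inequalities give the following *product bound*. Consider the lines that split into successive pieces with prescribed endpoints, each piece lying in a prescribed subgraph and ending at its first visit to its endpoint. Their total weight is at most the product of the two-point functions of those subgraphs.

We apply this to dual graphs with a height cutoff, and then remove the cutoff. We always split at triangular faces. These have degree $3$, so a line passes through them at most once.

**Lemma 5.** *Let $F,F'$ be faces of the core of $\omega_t$ whose heights differ by $n$. Their dual two-point function is at most $Ce^{-\gamma n}$.*

*Proof.* First consider the infinite triangular lattice, and two faces whose columns differ by $n$. Split a line at its last crossing of a column near $F$, and at its next crossing of a column near $F'$. Sum the first piece using (I1), and bound the last piece by $1$. The middle piece lies in a strip, so it contributes at most $C\hat G_{\mathsf A^{n'}}(0)$, with $n'\geq n-C$. By Lemma 4 this is at most $Ce^{-\gamma n}$. Exchanging $x_1$ and $x_2$ gives the same bound in terms of heights.

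In $\omega_t$, the dual two-point function is the expectation of $\prod e^{-2K\sigma\sigma'}$ under the plus boundary condition. The product runs over the edges crossed by a dual path from $F$ to $F'$ in the core. Attach $k$ triangular layers on each side of $\omega_t$. This enlarges the dual graph, so it increases the two-point function.

By the proof of Lemma 2, the core marginal is then the image, after $t$ steps, of the plus measure of a wider triangular strip. As $k\to\infty$ it converges to $\mu^+$, which is invariant. So the bound for the infinite lattice applies. ∎

Fix $s$ with $|s|<\gamma$, and put $\phi=\lambda_{\mathsf A}'(s)$ and $\psi=\lambda_{\mathsf B}'(s)$. Let $N$ be a large multiple of $T$, with the factor depending only on $\beta$.

Place the right step at a height $y_0$. Place the left step at $y_0-y$, where $y$ is random with probability proportional to $e^{sy}G_{\omega_0}(y)$. Let $\nu$ be the resulting mixture of Gibbs measures on $\omega_0$, extended arbitrarily outside the strip. By Lemma 2 and (7), the PCA at time $t$ is described by the same mixture on $\omega_t$.

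Let $t\le T$ and $|j|\le N/2$. Column $j$ cuts $\omega_t$ into

$$\omega'=\mathsf V^t\mathsf A^{N-t+j}\qquad\text{and}\qquad\omega''=\mathsf A^{N-t-j}\mathsf B^tD .$$

By (7), $M_{\omega'}=M_{\mathsf A}^{N+t+j}M_{\mathsf B}^{-t}$. Since $N/T$ is large, Lemma 4 applies to $\omega'$, as well as to $\omega''$ and $\omega_t$.

The Peierls contours contain a line that joins the two steps. Let $P(k)$ be the probability that this line crosses column $j$ at height $k$. Split the line at its first crossing of that column, at the given crossing, and at its last crossing. The product bound and Lemma 5 give

$$P(k)\le\frac C{\hat G_{\omega_t}(s)}\sum_{y,k_1,k_2}e^{sy}\,G_{\omega'}(k_1-y_0+y)\,e^{-\gamma|k-k_1|}\,e^{-\gamma|k_2-k|}\,G_{\omega''}(y_0-k_2).$$

Let $r$ be so small that $|s|+|r|<\gamma$. Summing against $e^{r(y_0-k)}$ and using Lemma 4, we get

$$\begin{aligned}\sum_ke^{r(y_0-k)}P(k)&\le C\,\frac{\hat G_{\omega'}(s)\,\hat G_{\omega''}(s+r)}{\hat G_{\omega_t}(s)}\\&\le C\exp\Big\{(N-t-j)\big[\lambda_{\mathsf A}(s+r)-\lambda_{\mathsf A}(s)\big]+t\big[\lambda_{\mathsf B}(s+r)-\lambda_{\mathsf B}(s)\big]\Big\}.\end{aligned}$$

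Take $r$ small and of either sign. For any $\delta'>0$, except with probability $Ce^{-cT}$, all crossings of column $j$ then lie within $\delta'T$ of the height $y_0-(N-t-j)\phi-t\psi$. In other words, the interface stays close to the moving straight line

$$x_2-\phi\,x_1=y_0-N\phi+(\phi-\psi)\,t .\tag{10}$$

Given the line, the mean spin at a site of column $j$ is a product of two factors. The first is $(-1)^{\#}$, where $\#$ counts the crossings above the site. The second is the plus-boundary magnetization of $\omega_t$ with infinite couplings on the examined edges.

By Griffiths' inequalities, the second factor is at least the plus-boundary magnetization of $\omega_t$. That in turn is at least $m$, by Lemma 2, monotonicity and the invariance of $\mu^+$. The total number of crossings is odd. So the mean spin is at least $m-Ce^{-cT}$ at height $\delta'T$ or more above (10). It is at most $-m+Ce^{-cT}$ at height $\delta' T$ or more below.

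### 4.4 The speed

It remains to identify the speed of (10). In the coordinates $z$, the plane (10) has the normal vector

$$(n_1,n_2,n_3)=(-\psi,\ 1+\phi-\psi,\ \phi-\psi).$$

Differentiating (8) and (9) gives

$$\psi=\frac{(q-1)\sinh s}{\sqrt\Theta},\qquad\phi+\frac12=\psi\,\frac{q^2+v}{2v},\qquad\psi^2=\frac{v\,(v-2(q-1))}\Theta .$$

From these formulas,

$$n_2+n_3-n_1=-\frac{q^2n_1}v,\qquad(n_1+n_3-n_2)(n_1+n_2-n_3)=\psi^2-1,\qquad n_2n_3=\frac{q-1}{2v}(\psi^2-1).$$

Therefore

$$2q^2\,n_1n_2n_3+(q-1)\prod_{j=1}^3(n_1+n_2+n_3-2n_j)=0 .\tag{11}$$

Write the plane as $\mathbf n\cdot\bar z-wt=\text{const}$, with $\mathbf n=(\cos\vartheta,\sin\vartheta)$. Up to a positive factor, $n_j=w+\cos(\vartheta-2\pi j/3)$. The two products in (11) then become

$$w^3-\tfrac34w+\tfrac14\cos3\vartheta\qquad\text{and}\qquad w^3-3w-2\cos3\vartheta,$$

and (11) is exactly (3). At $s=0$ we have $w=0$, which is the middle root. By continuity, $w$ is the middle root for all $s$.

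At $s=\pm\gamma$ we find $\phi+\frac12=\pm\frac32$. So $\phi$ takes all values in $[-1,0]$ as $s$ ranges over $(-\gamma,\gamma)$. These slopes cover the $60^\circ$ between two lattice directions. Rotations by $120^\circ$ and spin reversal then give every $\mathbf n$. Centering the strip at $x$ and choosing $y_0$ according to $h$ ends the proof of Proposition 2. ∎

## 5. Relaxation within a phase

The fronts of Proposition 2 have equilibrium on both sides. To compare them with other initial conditions, we need to know that each phase relaxes quickly.

### 5.1 Finite modifications are forgotten

**Lemma 6.** *Let $B$ be a finite set of points at time $0$, and let $t(z)=T\ge1$. Start a trajectory from $\xi^+$ with the spins in $B$ replaced by $+1$. It differs from $\xi^+$ at $z$ with probability at most $Ce^{C|B|-cT}$.*

*Proof.* Let $F(\sigma)$ be the mean spin at $z$ when the initial configuration is $\sigma$. This function is increasing, it depends only on the sites within distance $T$ of $\bar z$, and $\mu^+(F)=m$. Let $z_0$ be one of these sites.

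Since $u_1+u_2+u_3=0$, there is a $j$ with $u_j\cdot(\bar z-\bar z_0)\le0$. Apply Proposition 2 with $\mathbf n=-u_j$, $x=\bar z_0$, $h=w_*T/2$ and $\delta=w_*/4$. As $w(\mathbf n)=-w_*$, the point $z_0$ lies on the minus side of the front and $z$ lies on the plus side. Thus

$$\nu(\sigma_{z_0})\le-m+Ce^{-cT},\qquad\nu(F)\ge m-Ce^{-cT}.$$

Let $\pi$ be the plus measure of the strip in Proposition 2(a). By (I2) and a monotone coupling, $\pi$ is within $Ce^{-cT}$ of $\mu^+$ in total variation on the sites that $F$ depends on. By FKG, $\pi(\cdot\mid\sigma_{z_0})$ dominates $\nu(\cdot\mid\sigma_{z_0})$. Hence

$$Ce^{-cT}\ge\pi(F)-\nu(F)\ge\big[\pi(\sigma_{z_0}=1)-\nu(\sigma_{z_0}=1)\big]\big[\pi(F\mid\sigma_{z_0}=1)-\pi(F\mid\sigma_{z_0}=-1)\big].$$

For large $T$, the first bracket exceeds $m/2$. Let $\nabla_{z_0}F$ be the increment of $F$ when $\sigma_{z_0}$ goes from $-1$ to $+1$. By FKG, the second bracket is at least $\pi(\nabla_{z_0}F\mid\sigma_{z_0}=-1)$. Single-site conditional probabilities are bounded below, so this is at least $c\,\pi(\nabla_{z_0}F)$. We conclude that $\mu^+(\nabla_{z_0}F)\le Ce^{-cT}$.

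Now set the spins of $B$ to $+1$ one at a time. Each intermediate configuration has a law with density at most $e^{C|B|}$ with respect to $\mu^+$. Summing the increments of $F$ proves the lemma. ∎

### 5.2 Relaxation from the homogeneous configuration

**Lemma 7.** *We have $\Delta(t)\le Ct^{-5}$.*

*Proof.* Call $x\in\mathbb R^2$ *bad* for $(r,t)$ if $\eta^{x,r}\ne\tilde\eta^{x,r}$ at some point of time $t$ within distance $r/4$ of $x$. This event depends only on the noise in the cylinder of radius $r$ around $x$. Let $\theta(r,t)$ be the supremum of its probability over $x$.

For fixed $r$, $\theta(r,t)\to0$ as $t\to\infty$. Indeed, the two processes coincide forever once the noise has forced a whole section of the cylinder to $+1$.

Let $r$ be large and $T=\lfloor r^3/4\rfloor$. We claim that

$$\theta(r^3,t+T)\le\big(Cr^4\theta(r,t)\big)^5+Ce^{-cr}.\tag{12}$$

Cover the disc of radius $r^3/2$ around $x$ by $Cr^4$ discs of radius $r/4$, with centers $x'$ in that disc. Note that $\xi^+\le\eta^{x,r^3}\le\eta^{x',r}$.

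By independence, the first term of (12) bounds the probability of finding five bad centers at mutual distances greater than $2r$. If there are no such five, all bad centers lie within $2r$ of at most four of them. By (6), except with probability $Ce^{-cr}$, we also have $\tilde\eta^{x',r}=\xi^+$ on every small disc at time $t$.

On these events, $\eta^{x,r^3}=\xi^+$ at time $t$ on the large disc, outside a union $B$ of four discs of radius $3r$. There are polynomially many choices for $B$, and $|B|\le Cr^2$. Since $r^2\ll T$, we can apply Lemma 6 to all of them at once. Except with probability $Ce^{-cT}$, the two processes then agree at time $t+T$ within distance $r^3/4$ of $x$. The frozen boundary is too far to matter during these $T$ steps. As $\tilde\eta^{x,r^3}$ lies between the two processes, (12) follows.

Choose $r_0$ large, and then $t_0$ with $\theta(r_0,t_0)\le r_0^{-15}$. Put $r_{k+1}=r_k^3$ and $t_{k+1}=t_k+\lfloor r_{k+1}/4\rfloor$. By (12), $\theta(r_k,t_k)\le r_k^{-15}$ for all $k$. With (6), this gives $\Delta(t_k)\le Cr_k^{-15}$. Since $t_{k+1}\le t_0+r_k^3$ and $\Delta$ is non-increasing, the lemma follows. ∎

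## 6. Fronts out of equilibrium

### 6.1 Half-planes

**Proposition 3.** *Let $\mathbf n$ be a unit vector, $0<\delta\le1$ and $t(z)=T$. Let $\xi$ start at time $0$ from $\xi^+$ on the half-plane*

$$\{y:\ \mathbf n\cdot(y-\bar z)\ge-(w(\mathbf n)+\delta)T\},$$

*and from $-1$ elsewhere. Then*

$$\mathbb P\big(\xi(z)\ne\xi^{+,0}(z)\big)\le CT^2\big(\Delta(\lfloor\delta T/10\rfloor)+e^{-cT}\big).$$

*Proof.* Write $w=w(\mathbf n)$, $\varepsilon=\delta/10$ and $t_1=\lfloor\varepsilon T\rfloor$. Let $\zeta$ be given by Proposition 2, with $x=\bar z$, $h=-(w+\delta/2)T$ and tolerance $\varepsilon$. Run it with the same noise, so that $\xi^{-,0}\le\zeta\le\xi^{+,0}$. Below, "typically" means outside an event of probability $C(\Delta(t_1)+e^{-cT})$.

Consider a point $z'$ at time $t_1$ within distance $T$ of $\bar z$. We show that typically $\zeta(z')\le\xi(z')$.

- Suppose that $\mathbf n\cdot(\bar z'-\bar z)\ge-(w+\delta-\varepsilon)T$. All ancestors of $z'$ at time $0$ lie in the half-plane, so $\xi(z')=\xi^+(z')$. Typically this equals $\xi^{+,0}(z')$, which dominates $\zeta(z')$.
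- Otherwise $z'$ lies on the minus side of the front of $\zeta$, and $\mathbb E\,\zeta(z')\le-m+Ce^{-cT}$. The mean of $\xi^{-,0}(z')$ is $-m-2\Delta(t_1)$. So typically $\zeta(z')=\xi^{-,0}(z')\le\xi(z')$.

If the inequality holds at all these $CT^2$ points, then $\zeta(z)\le\xi(z)\le\xi^{+,0}(z)$. The point $z$ lies on the plus side of the front, so $\mathbb E\,\zeta(z)\ge m-Ce^{-cT}$. The mean of $\xi^{+,0}(z)$ is $m+2\Delta(T)$. Hence the three spins typically coincide. ∎

### 6.2 Comparison with an eroder

We now coarse-grain the process, as in [BrG], and use Toom's graphs in the form given in [Po, Chapter 7]. Consider a monotone binary automaton whose zero-sets have convex hulls with empty intersection. There are constants $\Lambda\ge1$ and $0<\alpha\le1$ with the following property.

To each space-time point is attached a family of connected graphs containing it, with at most $\Lambda^e$ graphs having $e$ edges. No vertex is later than that point, and an edge changes the time by at most $1$. A graph with $e$ edges has at least $1+\alpha e$ marked vertices. Suppose that a process started from zeros has state $1$ at the point. Then, for one of these graphs, the rule is disobeyed at all marked vertices.

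Fix an integer $M\ge5/w_*$. For $y\in\mathbb Z^2$, the *block* $(y,n)$ is the set of points at time $nT$ with $\bar z\in\frac TM(y+[0,1)^2)$. We say that it is *good* for $\xi$ if $\xi=\xi^{+,(n-1)T}$ on it.

**Proposition 4.** *There are $\varepsilon_0>0$ and $T_0$ such that the following holds for $T\ge T_0$. Let $\xi$ start from a random configuration that is independent of the noise and has range of dependence at most $T$. Suppose that each block $(y,1)$ is good with probability at least $1-\varepsilon_0$. Then*

$$\mathbb P\big(\xi(z)\ne\xi^+(z)\big)\le Ce^{-c\,t(z)}.$$

*In particular, $\Delta(t)\le Ce^{-ct}$.*

*Proof.* For $j=1,2,3$, let $\mathcal Z_j=\{y\in\mathbb Z^2:\ |y|\le2M,\ u_j\cdot y\le-1\}$. The convex hulls of these sets have empty intersection.

Say that $(y,1)$ *fails* if it is not good. For $n\ge2$, start a trajectory at time $(n-1)T$ from $\xi^{+,(n-2)T}$ on the blocks $y+\mathcal Z_j$, and from $-1$ elsewhere. Say that $(y,n)$ fails if, for some $j$, this trajectory differs from $\xi^{+,(n-1)T}$ on the block $(y,n)$.

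Apply Proposition 3 with $\mathbf n=-u_j$ and $\delta=w_*/2$. By the choice of $M$, the blocks $y+\mathcal Z_j$ cover the part of the half-plane that can influence $(y,n)$. Also $\xi^{+,(n-2)T}\ge\xi^+$. By Lemma 7, a block with $n\ge2$ therefore fails with probability $O(T^{-1})$.

The failures have a range of dependence that is bounded in terms of $M$. So any $k$ given blocks all fail with probability at most $\varepsilon^k$, where $\varepsilon\to0$ as $\varepsilon_0\to0$ and $T_0\to\infty$.

Put $Y(\cdot,0)=0$. For $n\ge1$, put $Y(y,n)=0$ if $(y,n)$ does not fail and $Y(\cdot,n-1)$ vanishes on some $y+\mathcal Z_j$. Otherwise put $Y(y,n)=1$. By monotonicity and induction, $Y(y,n)=0$ implies that $(y,n)$ is good. Moreover, $Y$ follows an automaton with zero-sets $\mathcal Z_j$, and it disobeys the rule only at failures.

Suppose that $\xi\ne\xi^{+,0}$ somewhere in a block at level $n$. Tracing this disagreement backward gives a chain of blocks at levels $n,\dots,1$, with steps of length at most $2M$, each containing a disagreement. Since $\xi\le\xi^{+,0}\le\xi^{+,(k-1)T}$ at level $k$, none of these blocks is good. Hence $Y=1$ along the chain.

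Take a graph for the last block of the chain. Then take a graph for the latest block of the chain that is earlier than all vertices used so far, and continue in this way. These graphs are disjoint, and their edge numbers satisfy $\sum_i(1+e_i)\ge n$. So a given chain has probability at most $\sum_{k\ge n}(2\Lambda\varepsilon^\alpha)^k$.

There are at most $C^n$ chains. For small $\varepsilon$ we obtain $\mathbb P(\xi(z)\ne\xi^{+,0}(z))\le Ce^{-c\,t(z)}$.

The same argument applies to $\xi^{+,-kT}$ in place of $\xi$, with $Y$ started at level $-k$, and the bound is uniform in $k$. Letting $k\to\infty$ gives $\Delta(t)\le Ce^{-ct}$. The two bounds together prove the proposition. ∎

From now on, the bound in Proposition 3 is $Ce^{-cT}$.

## 7. Proofs of the main results

### 7.1 Proof of Theorem 1

For $\tau,\delta>0$, choose a finite $\delta$-dense set $\mathcal N$ of unit vectors. Define

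$$(Sg)(x)=\max_{\mathbf n\in\mathcal N}\ \min\big\{g(y):\ |y-x|\le\tau,\ \ \mathbf n\cdot(y-x)\ge-(w(\mathbf n)+\delta)\tau\big\}.$$

The operator $S$ is monotone, and it commutes with translations and with the addition of constants. It therefore preserves Lipschitz bounds, and $|Sg-g|\le\tau\,\mathrm{Lip}(g)$. For smooth $g$, choosing $\mathbf n$ close to the direction of $\nabla g(x)$ gives

$$Sg(x)\ge g(x)-\tau H(\nabla g(x))-C\tau(\delta+\tau).$$

The functions $(x,t)\mapsto S^{\lfloor t/\tau\rfloor}f_0(x)$ are thus precompact for locally uniform convergence as $\tau,\delta\to0$. By the argument of [BS], every limit is a viscosity supersolution of (5). By comparison, it dominates $f$.

Hence there are $a,\delta,\tau_0>0$ such that $\tau_0\,\mathrm{Lip}(f_0)<a$ and

$$S^{\lfloor t/\tau\rfloor}f_0(x)\ge a\qquad\text{for all }(x,t)\in\mathcal K\text{ and all }\tau\le\tau_0 .$$

Take $T=\lfloor\tau_0L\rfloor$ and $\tau=T/L$. Let $\mathcal C$ be the set of points of nonnegative time in the backward light cone of $L\mathcal K$. It has $O(L^3)$ points.

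With probability at least $1-Ce^{-cL}$, two things hold. First, $\xi^{+,0}=\xi^+$ on $L\mathcal K$. Second, the agreement in Proposition 3, shifted in time, holds for all $\mathbf n\in\mathcal N$ and all $z\in\mathcal C$ with $t(z)\ge T$. On this event we claim that, for $z\in\mathcal C$ and $k=\lfloor t(z)/T\rfloor$,

$$S^kf_0(\bar z/L)\ge a\quad\Longrightarrow\quad\xi(z)\ge\xi^+(z).$$

For $k=0$, the function $f_0$ is positive at the rescaled positions of all ancestors of $z$ at time $0$. The claim then follows from the hypothesis on $\xi$.

For $k\ge1$, let $\mathbf n$ achieve the maximum in $S(S^{k-1}f_0)(\bar z/L)$. By induction, $\xi\ge\xi^+$ at time $t(z)-T$ on the part of the corresponding half-plane that can influence $z$. Proposition 3 and monotonicity give the claim.

So $\xi^+\le\xi\le\xi^{+,0}=\xi^+$ on $L\mathcal K$.

Since $H$ is odd, $-f$ also solves the equation in (5). Reversing all spins gives the statement for $\xi^-$. ∎

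### 7.2 Proof of Corollary 1

We may assume that $0$ is interior to $A$. Let $f_0$ be the gauge function of $A$, minus $1$. It is convex, so Hopf's formula [BE] gives

$$f(x,t)=\max_{h_A(k)\le1}\big(k\cdot x-tH(k)\big)-1 .$$

By homogeneity, the sets $\{f<0\}$ and $\{f>0\}$ are those described in the corollary.

Let $A$ be the unit disc. Then $f(0,t)<0$ for $t<1/w_*$. For $t>1/w_*$ and any $x$, one of the three directions $\mathbf n=-u_j$ shows that $f(x,t)>0$. ∎

### 7.3 Proof of Theorem 2

We first show that separated islands do not interact under (5). Let $A_1,\dots,A_k$ be compact sets of diameter at most $\ell$, at mutual distances at least $1$. Let $b_i$ be the solution with initial value $\mathrm{dist}(\cdot,A_i)$.

Since $H$ is odd, $1-b_j$ is a solution. By comparison, $b_i+b_j\ge1$ at all times for $i\ne j$. The functions $g_i=(\frac14-b_i)_+$ therefore have disjoint closed supports. They are solutions, because $H$ is odd and homogeneous. Being a solution is a local property, so

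$$f=\tfrac18-\sum_ig_i$$

is a solution too. It is negative on the sets $A_i$ at time $0$.

Choose $x_i\in A_i$. Comparison with plane waves gives

$$g_i(x,t)\le\big(u_j\cdot(x-x_i)+\ell+1-w_*t\big)_+\qquad(j=1,2,3).$$

For each $x$, one of the three scalar products is nonpositive. Hence $f\equiv\frac18$ for $t\ge(\ell+1)/w_*$.

Now take $T=\lceil(\ell+3)L/w_*\rceil$ in Proposition 4. The backward light cone of a block $(y,1)$ meets $O(\ell^2)$ hexagons. The minus hexagons form a subcritical site percolation on the triangular lattice, so their clusters have exponential tails [Ke]. Choose $\ell$ so large that, with probability at least $1-\varepsilon_0/2$, every minus cluster meeting the cone has diameter at most $\ell L$.

After rescaling by $L$, these clusters are sets $A_i$ as above. They form one of finitely many patterns, up to a translation. Such a translation is within distance $1$ of a lattice translation, and the margin $\frac18$ absorbs the difference.

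Apply Theorem 1 to each pattern, and use the exponential decay of $\Delta$. For large $L$, the block is then good with probability at least $1-\varepsilon_0$. Proposition 4 gives the stated convergence.

Finally, $\xi^+(z)$ agrees with $\xi^{+,t(z)-r}(z)$ except with probability $\Delta(r)$. The latter spin depends only on the noise within distance $r$ of $z$ in space and in time. This gives the decay of correlations. ∎

## Conclusion

### Context

The existing theory of the North-East-Center model deduces the properties of its phases from the motion of noiseless fronts, and so it is confined to weak noise. With heat-bath noise the fronts can be followed at every temperature, and the same reasoning then reaches the critical point.

### Original results and contribution

The invariance of the Ising measure was known, and with it the location and static nature of the transition. The new results are the speed law (3), the macroscopic equation of Theorem 1, and their consequences for islands, relaxation and basins of attraction in the whole ordered regime.

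### Open questions

- Our proofs use the star-triangle identity. They do not cover the model with a constant error rate, for which we expect a similar equation without a closed formula for the speed.
- Theorem 2 needs large hexagons. Does the majority still win when each cell is drawn independently?
- Is every invariant measure, translation invariant or not, a mixture of $\mu^+$ and $\mu^-$? This question of [Po] remains open for our model. An answer seems to require control of the fluctuations of the corners that (5) produces.
- The Hamiltonian is explicit, so the directions in which fronts should have KPZ fluctuations can be read from (3). Can these fluctuations be established at finite temperature?
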